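\documentclass[oneside]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\osc}{osc}
\newcommand{\eps}{\varepsilon}
\newcommand{\beps}{\bar\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}

\begin{document}
\title[Blow-up for the Kirchhoff equation in the whole space]
{Blow-up for the Kirchhoff equation\\ in the whole space\\ with rapidly decaying data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Kirchhoff equation $u_{tt}=m(\|\nabla u\|_{L_2}^2)\Delta u$ in $\mathbb R^d$, $d\ge1$, for a class of nonlinearities which contains the classical one, $m(\varsigma)=1+\varsigma$. Owing to dispersion, data that are small in a weighted Sobolev space give global solutions. We prove that neither the weight nor the smallness can be dropped: there exist Schwartz data, arbitrarily small in any given Sobolev norm, for which the solution blows up in finite time in every space $H^s\times H^{s-1}$ with $s>1$.
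\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Kirchhoff equation is one of the oldest quasilinear wave equations. Its nonlinearity is a single function of time, so all Fourier components of a solution satisfy the same linear equation, in which the frequency is a spectral parameter. Bernstein \cite{Be} proved in 1940 that a string with analytic data vibrates for all time. In the whole space a different mechanism works in favour of global existence: the spectrum of the Laplacian is continuous, the components lose coherence, and the coefficient of the linear equation tends to a constant.

In this paper we study the Cauchy problem
\begin{equation}\label{K}
u_{tt}=m\bigl(\|\nabla u\|^2_{L_2(\mathbb R^d)}\bigr)\Delta u,\qquad u(0)=u_0,\quad u_t(0)=u_1,
\end{equation}
in $\mathbb R^d$, $d\ge1$. We assume that
\begin{equation}\label{conditions}
m\in C^\infty[0,+\infty),\qquad m>0,\qquad m'(0)>0,\qquad 2m(0)m''(0)\ne3m'(0)^2.
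\end{equation}
The classical nonlinearity $m(\varsigma)=1+\varsigma$ satisfies these conditions. The problem is locally well-posed.

\begin{prop}[\cite{AP}]\label{prop local}
For $(u_0,u_1)\in H^s\times H^{s-1}$, $s\ge\frac32$, the problem \eqref{K} has a unique maximal solution with $(u,u_t)\in C([0,t_\infty),H^s\times H^{s-1})$, where $0<t_\infty\le+\infty$.
\end{prop}

Greenberg and Hu \cite{GH} for $d=1$, and D'Ancona and Spagnolo \cite{DS} in higher dimensions, showed that $t_\infty=+\infty$ if the data are small in a weighted Sobolev space; see \cite{MR} for later extensions. Two questions remain. Is smallness in an ordinary Sobolev space enough? Baldi and Haus \cite[Section 1.3]{BH1} single this out as the main open question in $\mathbb R^d$. Is rapid decay enough, without smallness? We show that even both properties together are not enough.

\begin{thm}\label{main}
Let $d\ge1$ and let the conditions \eqref{conditions} hold. For every $s_0\ge1$ and $\epsilon_0>0$ there exist real radial Schwartz functions $u_0,u_1$ with
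$\|u_0\|_{H^{s_0}}+\|u_1\|_{H^{s_0-1}}<\epsilon_0$
such that $t_\infty<+\infty$ and, for every $s>1$,
\begin{equation*}
\|u(t)\|_{H^s}+\|u_t(t)\|_{H^{s-1}}\rightarrow+\infty\text{ as }t\rightarrow t_\infty.
\end{equation*}
\end{thm}

The range $s>1$ is the largest possible, because the energy is conserved. The last condition in \eqref{conditions} cannot be omitted. It fails for Pohozaev's nonlinearity $m(\varsigma)=(a+b\varsigma)^{-2}$, for which additional conservation laws give global solutions \cite{Po,BM,BHMP,CKV}. Our data are not compactly supported, and for such data we do not have the answer.

Ghisi and Gobbino \cite{GG1} showed that a heteroclinic connection between two simple modes, for a suitable $m$, leads to blow-up for a forced equation. Recently they constructed a blow-up counterexample \cite{GG2}. Simple modes are built on eigenfunctions, and as far as we know these works do not cover \eqref{K} with decaying data. On tori, Baldi and Haus \cite{BH2} found resonant terms of degree five which exchange energy between frequencies, and in \cite{BGGH} these terms were used to produce small chaotic oscillations of Sobolev norms.

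Our starting point is Simonov's analysis \cite{S} of the slowly decaying Wigner--von Neumann potential. There a Harris--Lutz transformation \cite{HL} leaves only the resonant harmonic, and in a rotating frame one obtains a model system with the eigenvalues $\pm(\text{amplitude}^2-\text{detuning}^2)^{1/2}$. Solutions change exponentially in the hyperbolic region. They stop doing so when the slowly varying amplitude takes the system through the turning point into the elliptic region. For \eqref{K} a potential of this type, as a function of time, is produced by the solution itself.

We place \emph{main modes} at almost dyadic frequencies and a tiny \emph{satellite} next to each of them. While a main mode is large, its satellite is in the hyperbolic region, and the pair makes excursions along a homoclinic loop. Each excursion moves a little energy between neighbouring main modes. The lower modes act as an almost periodic force, and the zeroes of its Melnikov function are the times at which an excursion can be followed by a return to the saddle. Choosing among these zeroes we move most of the energy to the next main mode. This is a form of Arnold's mechanism \cite{Ar,DLS}. The next satellite is then used to take the old one into the elliptic region.

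In the continuous spectrum each mode has to be a band of frequencies. The band must be narrow enough to stay coherent, whereas Schwartz decay requires its initial amplitude to be smaller than every power of its width. We reconcile these demands by observing that the admissible width depends only on how much a mode \emph{decreases}, and by making the decay rate of a satellite negligible compared with its earlier growth rate.

The paper is organized as follows. In Section \ref{s prelim} we fix the variables and the parameters. In Section \ref{s reduction} we reduce the equation to a model system. Sections \ref{s elliptic} and \ref{s hyperbolic} treat the elliptic and the hyperbolic modes. In Section \ref{s transfer} we choose the excursions, in Section \ref{s matching} we match consecutive stages, and in Section \ref{s proof} we prove Theorem \ref{main}.

We denote by $\osc f$ the diameter of the range of $f$ on the interval considered.

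\section{Preliminaries}\label{s prelim}

\subsection{The spectral form of the equation}
Multiplying $t$ and $u$ by constants we may assume that $m(0)=1$ and $m'(0)=4$. Let $\varphi$ be a smooth real function on $(0,+\infty)$ vanishing near zero, and $d\mathfrak m=\varphi^2d\lambda$. We look for $u$ whose unitary Fourier transform at the points of modulus $\lambda$ equals
\begin{equation}\label{ansatz}
(|\mathbb S^{d-1}|\lambda^{d-1})^{-\frac12}\varphi(\lambda)U(t,\lambda)
\end{equation}
with real $U$. Let $\varsigma:=\|\nabla u\|^2=\int\lambda^2U^2d\mathfrak m$ and $V:=m(\varsigma)$. In the spirit of \cite{BH1} put
\begin{equation*}
z:=V^{\frac14}\lambda U-iV^{-\frac14}U_t,\qquad\tau:=\int_0^t\sqrt V,
\end{equation*}
and denote $\tau$-derivatives by a prime. The equation $U_{tt}+\lambda^2VU=0$ becomes
\begin{equation}\label{system}
z'=i\lambda z+q\bar z,\qquad q=-\varkappa Y,\qquad Y:=\int\lambda\Im z^2\,d\mathfrak m,
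\end{equation}
where $\varkappa:=\frac14m^{-3/2}\,dm/d\varsigma$, and $\varsigma$ is recovered from
$r:=\int(\Re z)^2d\mathfrak m=\varsigma\sqrt{m(\varsigma)}$.
Conversely, \eqref{system} gives $r'=-(1+2\varkappa r)Y$. Hence $\varsigma'=-Y/\sqrt V$ and $q=V'/(4V)$, so a solution of \eqref{system} with small $r$ gives a solution of \eqref{K}. Also
\begin{equation*}
\varkappa'=\gamma Y,\qquad\gamma:=-m^{-\frac12}\,d\varkappa/d\varsigma.
\end{equation*}
By \eqref{conditions}, $\gamma\neq0$ at $r=0$. Below $r$ is so small that $|\varkappa-1|\le0.01$ and $\gamma$ is separated from zero.

The system \eqref{system} is semilinear in $L_2(\lambda\,d\mathfrak m)$ with a smooth nonlinearity. Its solutions depend smoothly on the data and continue while this norm is bounded. Where $z\ne0$, the function $w:=\ln z$ satisfies
\begin{equation}\label{w}
w'=i\lambda+q\,\bar z/z.
\end{equation}
Derivatives of $w$ with respect to parameters are estimated by the following lemma.

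\begin{lem}\label{lem Wronskian}
Let $z\ne0$ satisfy $z'=i\lambda z+q\bar z$ with real $q$, and let $v'=-2iq(\bar z/z)\Im v+f$ on $[\tau^0,\tau]$. Put $\Omega(\tau^1):=\sup_{\tau^1\le\tau^2\le\tau}|z(\tau^1)/z(\tau^2)|^2$. Then
\begin{equation*}
|v(\tau)|\le\Bigl(1+2\int_{\tau^0}^\tau|q|\Bigr)\Bigl(\Omega(\tau^0)|v(\tau^0)|+\int_{\tau^0}^\tau\Omega|f|\Bigr).
\end{equation*}
\end{lem}

\begin{proof}
We have $(|z|^2\Im v)'=|z|^2\Im f$, so $|\Im v|$ is bounded by the second factor. It remains to integrate $|v'|\le2|q||\Im v|+|f|$.
\end{proof}

\subsection{Modes and stages}
Let $\theta_0$ and $E_0$ be small positive numbers. Consider sequences with $\theta_k=\theta_0$ for $k\le0$, $\lambda_0=1$ and
\begin{equation*}
\theta_k(1-\theta_k^3)\le\theta_{k+1}\le\theta_k,\quad E_{k+1}=(1-\theta_k^2)E_k,\quad\lambda_{k+1}=2(1-3E_k)\lambda_k.
\end{equation*}
The \emph{level} $k$ starts from the largest integer for which $\lambda_k\le E_0^2$. Put
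\begin{equation*}
\mu_k:=\lambda_kE_k,\quad S_k:=E_k^{-\frac32},\quad g_k:=\theta_k/20,\quad\lambda_{k^*}:=\lambda_k+g_k\mu_k.
\end{equation*}
Level $k$ consists of the main mode $p=k$ and, for $k\ge0$, of the satellite $p=k^*$. The \emph{band} of the mode $p$ is the interval $|\lambda-\lambda_p|\le\delta_p$, where
\begin{equation}\label{widths}
\delta_k:=\exp(-E_k^{-\frac1{10}}),\qquad\delta_{k^*}:=\exp(-20\theta_kS_k).
\end{equation}
Fix a real $\varphi_0\in C_0^\infty(-1,1)$ with $\int\varphi_0^2=1$ and let $\varphi(\lambda):=\sum_p\delta_p^{-1/2}\varphi_0((\lambda-\lambda_p)/\delta_p)$. The bands are disjoint and each has $\mathfrak m$-measure one. We write
\begin{equation*}
z_p:=z(\cdot,\lambda_p),\quad N_p:=|z_p|^2,\quad X_p+iY_p:=z_p^2,\quad
\Omega_p(\tau):=\sup_{0\le\tau^1\le\tau^2\le\tau}\frac{N_p(\tau^1)}{N_p(\tau^2)}.
\end{equation*}
The initial value of $z$ is constant on each band. For main modes it is $i\sqrt{N_k(0)}$, where
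\begin{equation}\label{data}
\begin{gathered}
N_k(0)=\theta_0^2E_k\ \ (k\le-2),\qquad N_{-1}(0)=\theta_0E_{-1},\\
N_0(0)=(1-\theta_0)E_{-1},\qquad N_k(0)=\exp(-E_k^{-\frac15})\ \ (k\ge1).
\end{gathered}
\end{equation}
The initial values of the satellites will be chosen one after another. Until then a satellite is zero and is ignored.

\emph{Stage} $n\ge0$ is the interval $[\tau_n,\tau_{n+1}]$, where
\begin{equation*}
\tau_0:=0,\qquad\tau_n^*:=\tau_n+E_n^{-\frac54}/\mu_n,\qquad\tau_{n+1}:=\tau_n+S_n/\mu_n.
\end{equation*}
We call $[\tau_n,\tau_n^*]$ its \emph{active part} and $[\tau_n^*,\tau_{n+1}]$ its \emph{quiet part}, and we put $\tau_{-1}^*:=0$. The lengths of the stages decrease geometrically, so $\tau_\infty:=\lim\tau_n$ is finite.

When $n$ is fixed we write $\theta,g,\mu,S$ for $\theta_n,g_n,\mu_n,S_n$, and
\begin{equation*}
\eps:=E_n,\qquad\beps:=\eps^{\frac9{10}},\qquad W:=\ln^2\eps,\qquad x:=\mu(\tau-\tau_n).
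\end{equation*}
A dot denotes the derivative in $x$. Constants $C_0$ depend only on $m$, and $\theta_0$ is fixed small in terms of them. Constants $c,C>0$ and the symbols $O$ and $o$ (as $\eps\to0$) may also depend on a positive lower bound for $\theta$, and are otherwise uniform.

We always assume that $E_k\le\eps_*(\theta_k)$ for $k\ge0$, where $\eps_*$ is a positive non-decreasing function, small enough for the estimates below. This is compatible with
\begin{equation}\label{theta to 0}
\theta_k\rightarrow0,
\end{equation}
which we also assume. Indeed, take $\theta_{k+1}=\theta_k(1-\theta_k^3)$ whenever the restriction allows it, and $\theta_{k+1}=\theta_k$ otherwise.

From $\theta_{k+1}^{-3}\le\theta_k^{-3}+4$ and $\theta_{k+1}S_{k+1}\ge(1+\theta_k^2)\theta_kS_k$ we get
\begin{equation}\label{sums}
E_k\le C\eps\exp(-c(k-n)^{\frac13})\text{ for }k\ge n,\qquad\sum_{j<n}\theta_j^3S_j\le\theta S.
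\end{equation}

\section{Reduction to the model problem}\label{s reduction}

In Sections \ref{s reduction}--\ref{s transfer} we fix $n$ and work on a subinterval of $[\tau_{n-1}^*,\tau_{n+1}]$. Its length in the variable $x$ is at most $4S$. Let $\widehat E_p:=E_k$ for a mode of level $k\le n$, and $\widehat E_p:=4^{n-k}\eps$ for $k>n$. We assume that
\begin{equation}\tag{A}
|z|^2\le100\widehat E_p\text{ on band }p,\quad\Omega_k\le E_k^{-1},\quad\Omega_{k^*}\le e^{5\theta_kS_k},\quad\int_0^\tau|q|\le\eps^{-2}.
\end{equation}
In particular, $|Y|,|q|,|r'|\le C_0\mu$.

A level, and its modes, are called \emph{low} if $\lambda_k<\eps^3\lambda_n$, and \emph{upper} otherwise. For upper levels $\eps_k:=\max\{E_k,\eps\}\le\beps$. The upper bands contribute $O(\beps)$ to $\varsigma$, and the low bands contribute $O(\mu\eps^2\beps)$ to $Y$ and to $\varsigma'$. Thus $V=V_0+O(\beps)$ with a constant $V_0$. Let $\varkappa_0,\gamma_0$ be the corresponding values of $\varkappa,\gamma$.

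We also consider families of solutions with a common $V_0$, whose initial data depend on the parameter only through a positive factor multiplying one satellite. The derivative in the parameter at a fixed $\tau$ is denoted by $\partial$.

First we show that an upper band behaves as a single frequency.

\begin{lem}\label{lem band}
On the band of an upper mode $p$,
\begin{equation*}
|w-w_p|\le\eps^{10},\qquad|\partial(w-w_p)|\le\eps^{10}\int_0^\tau|\partial q|.
\end{equation*}
\end{lem}

\begin{proof}
The functions $\partial_\lambda w$, $\partial w-\partial w(0)$ and $\partial_\lambda\partial w$ vanish at zero. By \eqref{w} they solve the equation of Lemma \ref{lem Wronskian} with $|f|$ bounded, respectively, by
\begin{equation*}
1,\qquad|\partial q|,\qquad(2|\partial q|+4|q||\Im\partial w|)|\partial_\lambda w|.
\end{equation*}
As long as $|w-w_p|\le1$ on $[0,\tau]$, we have $\Omega\le e^4\Omega_p$. Since $\tau\le\eps^{-3}$, we obtain $|\partial_\lambda w|\le C\eps^{-5}\Omega_p$ and $|\partial_\lambda\partial w|\le C\eps^{-11}\Omega_p^3\int_0^\tau|\partial q|$. By \eqref{widths} and (A), $\delta_p\Omega_p^3\le\eps^{22}$. Integration in $\lambda$ completes the proof.
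\end{proof}

Put
\begin{equation*}
\cU:=\sup_{\text{low }\lambda}|\partial w|+\sup_{\text{upper }p}\frac{N_p}{\widehat E_p}|\partial w_p|+\eps\int_0^\tau|\partial q|.
\end{equation*}
Then $|\partial q|\le C_0\mu\,\cU$. We write $O^*(A)$ for a quantity which is $O(A)$ and has $\partial$-derivative $O(A\,\cU)$; in the equation for a mode $p$ we allow $O(A(\cU+|\partial w_p|))$. From now on sums over modes run over the upper modes. By Lemma \ref{lem band},
\begin{equation}\label{Y}
Y=\sum_p\lambda_pY_p+O^*(\mu\eps^2).
\end{equation}

\begin{lem}\label{lem HL}
For an upper mode $p$ of level $k$ there exists $L_p=O^*(\eps_k)$ such that $\tilde z_p:=z_p-L_p\bar z_p$ satisfies
\begin{equation}\label{HL}
\tilde z_p'=i\lambda_p\tilde z_p+\frac i2\varkappa\lambda_k(\tilde z_k^2+\tilde z_{k^*}^2)\overline{\tilde z_p}+O^*(\mu\eps_k)\tilde z_p.
\end{equation}
\end{lem}

\begin{proof}
Take the Harris--Lutz transformation with
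\begin{equation*}
L_p:=\frac\varkappa4\sum_{l\ne k,k^*}\frac{\lambda_lz_l^2}{\lambda_l-\lambda_p}+\frac\varkappa4\sum_l\frac{\lambda_l\bar z_l^2}{\lambda_l+\lambda_p}.
\end{equation*}
The series are majorised by $C\sum_l\min\{1,\lambda_l/\lambda_k\}\widehat E_l\le C\eps_k$. Since $(z_l^2)'=2i\lambda_lz_l^2+2qN_l$, formula \eqref{Y} gives
\begin{equation*}
q-L_p'+2i\lambda_pL_p=\frac i2\varkappa(\lambda_kz_k^2+\lambda_{k^*}z_{k^*}^2)+O^*(\mu\eps_k).
\end{equation*}
Substitute this into $\tilde z_p'=i\lambda_p\tilde z_p+(q-L_p'+2i\lambda_pL_p)\bar z_p-qL_pz_p$. Replacing $z$ by $\tilde z$ and $\lambda_{k^*}$ by $\lambda_k$ in the cubic term costs $O^*(\lambda_k\widehat E_k\eps_k)\tilde z_p$. The bounds for the derivatives follow termwise from $|\partial z_l^2|\le2\widehat E_l\,\cU$ and $|\partial r|\le C_0\,\cU$.
\end{proof}

On the low bands we put instead $\tilde z:=V_0^{1/4}\lambda U-iV_0^{-1/4}U_t=z(1+O(\beps))$. Then
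\begin{equation}\label{low}
\tilde z'=\lambda\bigl(i\sqrt{V/V_0}\,\Re\tilde z-\sqrt{V_0/V}\,\Im\tilde z\bigr),\qquad(\ln|\tilde z|)'=O(\lambda\beps).
\end{equation}
In both cases let $\tilde w:=\ln\tilde z$. For a set $\mathcal S$ of upper satellites, let $\cE$ be the supremum of the quantities
\begin{equation*}
\theta^4\!\int_0^\tau\!|\partial q|,\quad\theta^{-4}|\partial\tilde w|\ (\text{low }\lambda),\quad
\theta^{-4}|\Re\partial\tilde w_k|,\ |\Im\partial\tilde w_k|\ (\text{upper }k),\quad|\partial\tilde w_p|\ (p\in\mathcal S).
\end{equation*}
With $p$ running over the upper satellites, put
\begin{equation*}
\cG:=\sup_{p\notin\mathcal S}\frac{N_p}{\widehat E_p}|\partial w_p|,\qquad\beta:=\sup_p\frac{N_p}{\widehat E_p},\qquad\vartheta:=\sup_{k^*\in\mathcal S}\frac{\lambda_kN_k}\mu.
\end{equation*}

\begin{lem}\label{lem slow}
One has $\cU\le C_0(\cE+\cG)$ and, almost everywhere,
\begin{equation*}
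\dot\cE\le\bigl(C_0(\theta^4+\vartheta)+C\beta+o(1)\bigr)\cE+C\cG.
\end{equation*}
\end{lem}

\begin{proof}
For upper modes $|\partial\tilde w_p-\partial w_p|\le C\beps(\cU+|\partial w_p|)$. On the low bands $|\partial\tilde w-\partial w|\le C_0|\partial r|+C\beps|\partial w|$. Moreover, $|\partial r|$ is at most $C\beps\,\cU$ plus a multiple of $\sup_{\text{low}}|\partial w|$, with a coefficient that is small together with $E_0$. This gives the first claim and $|\partial r|\le C_0\theta^4\cE+C\beps\,\cU$.

The first quantity in the definition of $\cE$ grows at the rate at most $C_0\theta^4\cU$, and the second, by \eqref{low}, at the rate at most $C\eps^2\cU$. For the others divide \eqref{HL} by $\tilde z_p$ and differentiate. For a main mode the term $\frac i2\varkappa\lambda_k|\tilde z_k|^2$ affects only the imaginary part, and its derivative is bounded by $C_0\mu(|\Re\partial\tilde w_k|+|\partial r|)$. The terms with $\tilde z_{k^*}^2$ contribute at most $C\mu(\beta\cE+\cG)$. For $k^*\in\mathcal S$ the term with $\tilde z_k^2$ contributes at most $C_0\mu\vartheta(\cE+\cG)$. The remainders contribute $O(\mu\beps(\cE+\cG))$.
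\end{proof}

\section{Modes away from the resonance: elliptic case}\label{s elliptic}

\begin{lem}\label{lem elliptic}
On the low bands $\osc\ln|z|^2=O(\beps)$. If $k$ is an upper level and $N_k\le g_kE_k/2$, then $\osc\ln N_{k^*}\le\eps^{-2/3}$. If the satellite $k^*$ is zero, the same holds for every non-zero solution of the linear equation with $\lambda=\lambda_{k^*}$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{low}. The function
\begin{equation*}
H:=|\tilde z_{k^*}|^2-\frac{\varkappa_0}{g_kE_k}\bigl(\Im\overline{\tilde z_k}\tilde z_{k^*}\bigr)^2
\end{equation*}
is conserved by \eqref{HL} if the remainders are dropped and $\varkappa=\varkappa_0$. The same is true if the term $\tilde z_{k^*}^2$ is dropped as well. By the hypothesis $H$ is comparable with $N_{k^*}$. Hence $|H'|\le C\mu\beps H$ and $\osc\ln N_{k^*}\le C+C\beps S\le\eps^{-2/3}$.
\end{proof}

For the main modes we need one more order of accuracy. Assume in addition that
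\begin{equation}\tag{B}
N_k\le2E_k,\qquad N_{k^*}\le e^{-1/E_k}\ (k\ne n),\qquad\tfrac12\le\frac{N_k}{\theta_k^2E_k}\le2\ (k\le n-2).
\end{equation}
For an upper level $k\ne n$ define $F_k:=N_k+\varkappa Q_k$, where
\begin{equation*}
Q_k:=\frac{Y_k^2}2+\sum_{p\ne k}\frac{\lambda_p^2(N_pN_k-X_pX_k)-\lambda_p\lambda_kY_pY_k}{\lambda_p^2-\lambda_k^2}=O(\beps N_k).
\end{equation*}
For constant $\varkappa$ and discrete frequencies these are first integrals, in accordance with the integrability of Pohozaev's equation \cite{BM,BHMP,CKV}. Let $B_k:=z_k^2$ for $k\ne n$, $B_n:=z_n^2+z_{n^*}^2$, and
\begin{equation*}
J_k:=\tfrac14\gamma_0\lambda_k\Im(B_k^2\overline{B_{k+1}})\text{ for upper }k,\qquad J_k:=0\text{ otherwise}.
\end{equation*}

\begin{lem}\label{lem actions}
Let $k\ne n$ be an upper level.
\\
1. There exists $R_k=O(\beps^2)$ such that
\begin{equation}\label{F}
(\ln F_k-R_k)'=(J_{k-1}-J_k)/N_k+O(\mu\beps^2).
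\end{equation}
2. For $j\in\{k-1,k\}$, on every interval,
\begin{equation}\label{J}
\Bigl|\int\frac{J_j}{N_k}d\tau\Bigr|\le C\eps_j\Bigl(1+\int(\beps+\beta_j)dx\Bigr),
\end{equation}
where $\beta_j:=N_{n^*}/\eps$ for $j\in\{n-1,n\}$, and $\beta_j:=0$ otherwise.
\\
3. If $|k-n|\ge2$, then $\osc\ln N_k\le\eps^{1/4}$. Furthermore,
\begin{equation}\label{total}
\osc(N_{n-1}+N_n+N_{n^*}+N_{n+1})=o(\eps).
\end{equation}
\end{lem}

\begin{proof}
\emph{1.} From $N_p'=2qX_p$, $X_p'=-2\lambda_pY_p+2qN_p$ and $Y_p'=2\lambda_pX_p$ one checks that the term of $Q_k$ with the index $p$ has the derivative $2\lambda_pY_pX_k$. Thus $Q_k'=2X_k\sum_p\lambda_pY_p$, and \eqref{Y} gives
\begin{equation*}
(\ln F_k)'=\frac{\gamma_0}{N_k}Q_k\sum_p\lambda_pY_p+O(\mu\beps^2).
\end{equation*}
With the same error we omit the satellites other than $n^*$ and replace $\lambda_{n^*}$ by $\lambda_n$. Level $n$ then enters as one mode with $X_n+iY_n=B_n$, and $B_j'=2i\lambda_jB_j+O(\mu\widehat E_j)$ for all $j$.

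Expand the product into monomials, assigning the frequencies $2\lambda_j,-2\lambda_j,0$ to $B_j,\bar B_j,N_j$. The terms $\lambda_iY_iN_jN_k$ have the frequencies $\pm2\lambda_i$. The other terms have the frequencies $2(\pm\lambda_i\pm\lambda_j\pm\lambda_k)$. Such a frequency is comparable with the largest of the three numbers, except in two cases.

In the first case the two highest levels coincide and cancel. This cannot happen in the terms containing $X_jX_k$, because $X_lY_l=\frac12\Im B_l^2$. In the terms $Y_iY_jY_k$ the coefficient is then bounded by a multiple of the remaining $\lambda$.

In the second case the monomial is $B_j^2\overline{B_{j+1}}$ or its conjugate, with $k\in\{j,j+1\}$. With an admissible error we put $\lambda_{j+1}=2\lambda_j$ in its coefficient. The relevant terms are
\begin{align*}
&\tfrac13\lambda_j(X_jY_jX_{j+1}+2Y_j^2Y_{j+1})&&\text{for }k=j+1,\\
&\lambda_jY_j^2Y_{j+1}-\tfrac13\lambda_j(4X_jY_jX_{j+1}+2Y_j^2Y_{j+1})&&\text{for }k=j.
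\end{align*}
Both $X_jY_jX_{j+1}$ and $Y_j^2Y_{j+1}$ have the resonant part $\frac14\Im(B_j^2\overline{B_{j+1}})$. This gives $J_{k-1}-J_k$.

Every other monomial has a coefficient bounded by a multiple of its frequency. Integrating it by parts, with the factor $1/N_k$ included, we get a boundary term $O(\widehat E_i\widehat E_j)$ and a remainder $O(\mu\widehat E_i\widehat E_j)$. Summation proves \eqref{F}.

\emph{2.} Let $P:=\lambda_j\tilde z_j^4\overline{\tilde z_{j+1}^2}/|\tilde z_k|^2$, so that $|P|\le C\lambda_j\widehat E_j^2$. Then $J_j/N_k=\frac14\gamma_0\Im P+O(\mu\eps_j(\beps+\beta_j))$. By \eqref{HL}, $P'=(iD+O(\mu(\beps+\beta_j)))P$, where
\begin{equation*}
D:=12\mu_j+\varkappa_0(2\lambda_j|\tilde z_j|^2-\lambda_{j+1}|\tilde z_{j+1}|^2).
\end{equation*}
Here we used $4\lambda_j-2\lambda_{j+1}=12\mu_j$. By (B) and \eqref{HL}, $D\ge7\mu_j$ and $D'/D=O(\mu(\beps+\beta_j))$. Hence $P=(P/iD)'+O(\mu\eps_j(\beps+\beta_j))$ and $P/D=O(\eps_j)$, which proves \eqref{J}.

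\emph{3.} For $|k-n|\ge2$ the first two parts give $\osc\ln N_k=O(\beps^2S)=O(\eps^{0.3})$. The energy $\|u_t\|^2+\int_0^\varsigma m$ is conserved, so $\osc(\|u_t\|^2+V_0\varsigma)=O(\beps^2)$. By \eqref{low} the part of this expression coming from the low bands also oscillates by $O(\beps^2)$. The upper bands give $\sqrt{V_0}\sum_pN_p+O(\beps^2)$. The left-hand side of \eqref{total} is therefore $O(\beps\eps^{0.3})$.
\end{proof}

\section{The model problem: hyperbolic case}\label{s hyperbolic}

Put $(a,b):=(\varkappa_0/\eps)^{1/2}e^{-i\lambda_n\tau}(\tilde z_n,\tilde z_{n^*})$, $B:=a^2+b^2$ and $\kappa:=\varkappa/\varkappa_0=1+O(\beps)$. By Lemma \ref{lem HL},
\begin{equation}\label{model}
\dot a=\tfrac i2\kappa B\bar a+O^*(\eps)a,\qquad\dot b=igb+\tfrac i2\kappa B\bar b+O^*(\eps)b.
\end{equation}
For $\nu:=|a|^2+|b|^2$, $v+i\ell:=\bar ab$ and $h:=|b|^2-\kappa\ell^2/g$ this gives
\begin{gather}
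\dot\nu=O(\eps),\quad\dot\ell=gv+O(\eps|b|),\quad\dot v=(\kappa(\nu-2|b|^2)-g)\ell+O(\eps|b|),\label{lv}\\
\dot h=-\dot\kappa\ell^2/g+O(\eps|b|^2),\qquad\dot B=i\kappa\nu B+2igb^2+O(\eps).\label{hB}
\end{gather}
The point $b=0$ is a saddle with the exponents $\pm\sigma$, $\sigma:=\sqrt{g(\nu-g)}$, when $\nu$ exceeds the turning value $g$.

Without the remainders, for $\kappa=1$ and $h=0$, we have $\ddot\ell=\sigma^2\ell-2\ell^3$. The homoclinic solutions are $\ell=\pm\ell_0$, $B=\text{const}\cdot e^{i\nu x}\Gamma$, where
\begin{equation}\label{loop}
\ell_0=\sigma\sech\sigma(x-x_c),\quad\Gamma=\cos\alpha+i\sin\alpha\tanh\sigma(x-x_c),\quad\sin^2\frac\alpha2=\frac g\nu.
\end{equation}
This is verified by substitution, using $\nu\cos\alpha=\nu-2g$ and $\nu\sin\alpha=2\sigma$.

Let $\mathcal S$ consist of all upper satellites except $n^*$, and assume that
\begin{equation}\tag{C}
\theta/2\le\nu\le3,\qquad\vartheta\le20\sqrt\theta\,\sigma,\qquad N_p\le\eps\widehat E_p\ (p\in\mathcal S).
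\end{equation}
Then $\sigma\ge0.15\,\theta$, and $\alpha$ lies in a compact subset of $(0,\frac\pi4)$.

\subsection{Neighbourhood of the saddle}
Put
\begin{equation*}
\xi_\pm:=\sigma\ell\pm gv,\qquad|\xi|:=\max|\xi_\pm|,\qquad\cN:=\max\{|\partial\xi_+|,|\partial\xi_-|,\cE\}.
\end{equation*}
The \emph{box} is the set $|\xi|\le\rho$, $|b|<|a|$, where $\rho>0$ is a small constant depending on $\theta$. In the box $|\xi|$ is comparable with $|b|$, and $|\partial b|\le C\cN$. A solution in the box is \emph{outgoing} if $|\xi_+|>|\xi_-|$, and \emph{incoming} otherwise. We say that the tangent vector of a family is \emph{in the cone} if $|\partial\xi_+|=\cN\ne0$.

\begin{lem}\label{lem box}
Let \textup{(A)} and \textup{(C)} hold, and let the solution stay in the box.
\\
1. An outgoing solution remains outgoing, and $\ln|\xi|$ grows at a rate between $\frac34\sigma$ and $\frac54\sigma$. For an incoming solution $\ln|\xi|$ decreases at such a rate. When $|\xi_+|=|\xi_-|$, the sign of $h$ is opposite to that of $\xi_+\xi_-$.
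\\
2. The cone is invariant. Inside it $\ln\cN$ grows at the rate at least $\frac34\sigma$, and outside it at the rate at most $\frac14\sigma$.
\end{lem}

\begin{proof}
From \eqref{lv} and $v^2+\ell^2=|a|^2|b|^2$,
\begin{equation*}
\dot\xi_\pm=\pm\sigma\xi_\pm+O(|\xi|^3+\beps|\xi|),\qquad h=-\frac{\xi_+\xi_-}{\nu g^2}+O(|\xi|^4+\beps|\xi|^2).
\end{equation*}
Differentiating \eqref{model} we get $|\partial\dot\xi_\pm\mp\sigma\partial\xi_\pm|\le C(|\xi|+\beps)\cN$. Lemma \ref{lem slow} gives $\dot\cE\le(C_0\sqrt\theta\sigma+C|\xi|+o(1))\cN$. For small $\theta_0$ and $\rho$ the remainder in $\dot\xi_\pm$ is at most $\frac14\sigma|\xi|$, and the last two bounds are at most $\frac14\sigma\cN$. All the claims follow.
\end{proof}

In particular, solutions leave the box transversally through $|\xi_+|=\rho$. We choose $x_c$ in \eqref{loop} so that the homoclinic solution does this at $x=0$.

A compact interval of parameters is called a \emph{fan with base} $x_0$ if at $x=x_0$ all its members are in the box with $|\xi|\le\eps$ and with the tangent vector in the cone, and if their exit times $T$ fill exactly the interval $[x_0+W,x_0+W^2]$. Since $\partial\xi_+\ne0$ at the exit, we can and do take $T$ as the parameter. Then $\partial\xi_+=-\dot\xi_+$ at $x=T$, and by Lemma \ref{lem box}
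\begin{equation}\label{before}
|\xi|\le\eps+\rho e^{-c(T-x)},\qquad\cN\le Ce^{-c(T-x)}\qquad\text{on }[x_0,T].
\end{equation}
Thus at $x=x_0$ the values of $\xi$ and of all $w_k$ are the same for all members, up to $O(e^{-cW})$.

\subsection{Excursions}
In the rest of this section and in the next one we assume that (A), (B) and (C) hold for each solution as long as we follow it, and that bases of fans lie in $[0,\eps^{-5/4}]$. This will be checked in Section \ref{s matching}.

Take a level $j_*$ with $\omega:=2\lambda_{j_*}/\mu\in[1,2]$, and let $\eta:=E_{j_*}$. As $\eps\to0$, both $n-j_*$ and the number of levels below $j_*$ tend to infinity. In particular, $\eps=o(\eta)$. For a fan with base $x_0$ take one of its members and let $A_j:=z_{j_*+j}^2(x_0)/\eta$ for $j_*+j\le n-2$. Extend this finite sequence to $\mathbb Z$ by constants. By (B),
\begin{equation}\label{Aj}
c\le|A_0|\le C,\qquad|A_i|\le C(1.1)^{|i-j|}|A_j|.
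\end{equation}
With $\nu=\nu(x_0)$ in $\ell_0$, define the Melnikov function
\begin{equation}\label{M}
M(T):=-\frac{\gamma_0}{2\varkappa_0g}\Im\sum_{j\in\mathbb Z}2^j\omega A_j\int_{\mathbb R}e^{i2^j\omega(x-x_0)}\ell_0^2(x-T)dx.
\end{equation}
The Fourier transform of $\sech^2$ is positive and decays exponentially. Hence the series converges uniformly with all derivatives, and none of its terms vanishes identically.

\begin{lem}\label{lem Melnikov}
1. On every interval, with $\Xi:=|b||\partial b|+|b|^2\cE$,
\begin{equation*}
\osc h\le C\eta\Bigl(\sup|b|^2+\int|b|^2dx\Bigr),\qquad\osc\partial h\le C\eta\Bigl(\sup\Xi+\int\Xi\,dx\Bigr).
\end{equation*}
2. Consider a member of the fan, or of a fan with a later base contained in it, whose exit time satisfies $T\le x_0+W^2$. For every fixed large $R$ it is $o(1)$-close on $[T-R,T+R]$ to a homoclinic solution shifted by $T$, and at $x=T+R$
\begin{equation}\label{Melnikov}
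\bigl|h/\eta-M(T)\bigr|+\bigl|\partial h/\eta-\dot M(T)\bigr|\le Ce^{-cR}+o(1).
\end{equation}
\end{lem}

\begin{proof}
We have $\dot\kappa=\gamma Y/(\varkappa_0\mu)$. Fix $J\ge0$. The levels below $j_*-J$ contribute $O^*(\eta e^{-cJ})$ to $\dot\kappa$. For the levels above $j_*+J$ use the identity $\gamma\lambda_pY_p=-\frac12(\gamma X_p)'+O^*(\mu\widehat E_p)$. The satellites of the remaining levels are negligible by (B). Therefore
\begin{equation}\label{split}
\dot\kappa/\eta=f_0+\dot f_1+f_2,\qquad f_0:=\frac\gamma{\varkappa_0\mu\eta}\sum_{|k-j_*|\le J}\lambda_kY_k,
\end{equation}
where $f_1,f_2=O(e^{-cJ})$ and $\partial f_1,\partial f_2=O(e^{-cJ}(\cE+\cG))$. Insert \eqref{split} into \eqref{hB} and integrate the term with $\dot f_1$ by parts, using \eqref{lv}. With $J=0$ this proves the first claim.

By \eqref{before}, $h=O(\eta)$ up to the time $T+R$, and $\nu=\nu(x_0)+o(1)$. So \eqref{lv} implies the closeness to a homoclinic solution. By \eqref{w} and the Gronwall lemma, $\cE$ and $\partial b$ are bounded on $[T,T+R]$.

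Consider $\partial\nu$, the values of $\partial\tilde w$ on the low bands, and $\partial\tilde w_k$ for $|k-j_*|\le J$. They are $o(1)$ at the base, and by \eqref{HL} and \eqref{low} their $x$-derivatives are $O(\beps(\cE+|\partial b|))$. So they remain $o(1)$ up to the time $T+R$, and so do $\partial\kappa$ and $\partial f_0$. Since also $\partial h=O(\eta)$, every limit of $\partial\ell$ solves the linearisation of $\ddot\ell=\sigma^2\ell-2\ell^3$ and decays at $-\infty$. By the normalisation at the exit, $\partial\ell=-\dot\ell+o(1)$ on $[T-R,T+R]$.

Finally, \eqref{HL} gives $z_{j_*+j}^2/\eta=A_je^{i2^j\omega(x-x_0)}+o(1)$ for $|j|\le J$. Integrate \eqref{hB} and its $\partial$-derivative from the base to $T+R$. The term $f_0$ gives the partial sums of $M(T)$ and $\dot M(T)$ up to $Ce^{-cR}+o(1)$, uniformly in $J$ by the same integration by parts. The other terms give $O(e^{-cJ})+o(1)$. Taking $J$ large we obtain \eqref{Melnikov}.
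\end{proof}

\begin{lem}\label{lem fan}
Consider the fan with base $x_0$, or a fan contained in it, and let $x_1\ge x_0$ be its base. Let $T_1\in[x_1+W+1,x_0+W^2-1]$, $M(T_1)=0$ and $|\dot M(T_1)|\ge c$. Then this fan contains
\\
1. a member which returns to the box after an excursion near $T_1$ and stays incoming up to $\tau_{n+1}$;
\\
2. a fan with base $T_1+W$, on which the old exit time is $T_1+o(1)$.
\end{lem}

\begin{proof}
Restrict $T$ to an interval $I$ centred at $T_1$, of small fixed length, on which $|\dot M|\ge c/2$. For large $R$ all these members are in the box at the time $T_1+R$. They are incoming, with the same sign of $\xi_-$.

For the endpoints of $I$, Lemma \ref{lem Melnikov} shows that $h$ has opposite signs and $|h|\ge c\eta$ as long as they are incoming. By Lemma \ref{lem box} they become outgoing with opposite signs of $\xi_+$ and leave the box within the time $C\ln(1/\eta)<W$. The two sets of parameters which become outgoing by the time $\tau_{n+1}$, with $\xi_+>0$ and with $\xi_+<0$, are open, disjoint and non-empty. They cannot cover $I$, which proves the first claim.

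By transversality the new exit time is continuous, so it maps some subinterval of $I$ onto $[T_1+2W,T_1+W+W^2]$. On this subinterval Lemma \ref{lem box} gives $|b|\le Ce^{-0.7\sigma(x-T)}$ for $T\le x\le T_1+W/2$, and $|\xi|\le\eps$ at $T_1+W$. Hence $h=o(\eta)$ at $T_1+W/2$. By Lemma \ref{lem Melnikov}, $M(T)=o(1)$, that is, $T=T_1+o(1)$.

Suppose that the tangent vector does not enter the cone between the return to the box and $T_1+W/2$. Then $\cN\le Ce^{0.3\sigma(x-T)}$ and $\Xi\le Ce^{-c(x-T)}$ there. So $\partial h=o(\eta)$ at $T_1+W/2$, and therefore $|\partial h|\le\eta(Ce^{-cR}+o(1))$ at $T+R$. For large $R$ this contradicts \eqref{Melnikov}. Since the cone is invariant, the subinterval is a fan.
\end{proof}

\section{Transfer of energy}\label{s transfer}

The effect of an excursion depends on its time, and only zeroes of $M$ are available. The following lemma shows that they suffice, whatever resonances there are between the frequencies involved. In it we put $x_0=0$.

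\begin{lem}\label{lem selection}
Let $M$ be any function \eqref{M} subject to \eqref{Aj}. Let $\alpha$, the numbers $D_\pm$ and the vector $(c_-,c_+)$ range over compact subsets of $(0,\frac\pi4)$, $\mathbb R\setminus\{0\}$ and $\mathbb C^2\setminus\{0\}$, and put
\begin{equation*}
\Phi_k(T):=\Re\bigl(c_-e^{2ik\alpha}e^{iD_-T}+c_+e^{4ik\alpha}e^{iD_+T}\bigr).
\end{equation*}
For every $A>0$ there exist $L$ and $c>0$, independent of these data, with the following property. For every $W\ge L$ there are $K\le L$ and $0=T_0<T_1<\dots<T_K\le LW$ such that, for $1\le k\le K$,
\begin{equation*}
T_k-T_{k-1}\ge3W,\quad M(T_k)=0,\quad|\dot M(T_k)|\ge c,\quad\text{and}\quad\sum_{k=1}^K\Phi_k(T_k)\ge A.
\end{equation*}
\end{lem}

\begin{proof}
Write $M(T)=\Im\sum M_je^{i2^j\omega T}$. For a large integer $l$ put $P:=2\pi2^l/\omega$, $\chi:=|M_{-l-2}|$ and $G_k(T):=M(T+kP)-M(T)$. Only the terms with $j<-l$ enter $G_k$, so $\|G_k\|_{C^1}\le C\chi$, and $\chi\to0$ as $l\to\infty$. For fixed $T$ the almost periodic sequence $k\mapsto G_k(T)$ has a Fourier coefficient of modulus $\chi/2$ at the frequency $\frac\pi2$. Hence
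\begin{equation}\label{tail}
\sup_k|G_k(T)|\ge\chi/2>0.
\end{equation}

\emph{The set $Z$ of simple zeroes of $M$ is not empty.} The function $M$ is analytic, almost periodic, non-zero and has mean zero. So it has a zero $T^\circ$ of some odd order $j$. If $j>1$, take $k$ with $|G_k(T^\circ)|\ge\chi/3$. Then $M+G_k$ has a zero near $T^\circ$ at which $|M|$ is comparable with $\chi$. There $|\dot M|\ge c\chi^{1-1/j}>|\dot G_k|$, so this zero is simple.

\emph{For $D\ne0$ the function $e^{iDT}$ is not constant on $Z$.} Suppose that it is, and let $T^\circ\in Z$. For large $l$ and all $k$ there is a point of $Z$ very close to $T^\circ+kP$. Thus all multiples of $DP$ are close to $2\pi\mathbb Z$, which forces $DP\in2\pi\mathbb Z$. Then these points of $Z$ are exactly $T^\circ+kP$, contrary to \eqref{tail}.

Consequently there are $T^1,T^2\in Z$ such that $k\mapsto\Phi_k(T^1)-\Phi_k(T^2)$ has a non-zero coefficient. Its frequencies $\pm2\alpha,\pm4\alpha$ are distinct and non-zero modulo $2\pi$. So its modulus has a positive mean, while the partial sums of $\Phi_k(T^1)+\Phi_k(T^2)$ are bounded. It follows that $\sum_{k\le K}\max\{\Phi_k(T^1),\Phi_k(T^2)\}\to+\infty$. We thus find $T_1^\circ,\dots,T_K^\circ\in Z$ with $\sum\Phi_k(T_k^\circ)>A+1$.

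This property persists under small changes of the data, and the data form a compact set (with the product topology for $(A_j)$). So $K$, $|T_k^\circ|$ and $1/|\dot M(T_k^\circ)|$ can be bounded uniformly.

Fix a large $J$. By Dirichlet's principle, among a bounded number of the first positive multiples of $4W$ there is a number $\Theta$ for which $D_-\Theta$, $D_+\Theta$ and $2^{-J}\omega\Theta$ are as close to $2\pi\mathbb Z$ as we wish. Then $M(\cdot+k\Theta)$ is $C^1$-close to $M$ for $k\le K$. Take as $T_k$ the zero of $M$ near $T_k^\circ+k\Theta$.
\end{proof}

Let $y:=(y_-,y_+)$, where $y_\pm:=\ln(F_{n\pm1}/\eps)=\ln(N_{n\pm1}/\eps)+o(1)$.

\begin{lem}\label{lem step}
Suppose that $N_{n-1}\ge\theta^2\eps/2$ at the base $x_0$ of a fan. For every unit vector $\mathbf e\in\mathbb R^2$ it contains a fan with a base $x_1\le x_0+W^2$, reached after a bounded number of excursions, all members of which satisfy
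\begin{equation*}
\mathbf e\cdot(y(x_1)-y(x_0))\ge\eps,\qquad|y(x)-y(x_0)|\le C\eps\text{ on }[x_0,x_1].
\end{equation*}
\end{lem}

\begin{proof}
Shift $x$ so that $x_0=0$. Let $T_1,\dots,T_K$ be zeroes of the kind given by Lemma \ref{lem selection}. Applying Lemma \ref{lem fan} $K$ times we get a fan with base $x_1=T_K+W$. Its members have $\int_0^{x_1}|b|^2dx\le CK$, so the second inequality follows from Lemma \ref{lem actions}.

Let $\widehat B:=e^{-i\nu(0)x}B/\nu(0)$. By \eqref{hB} its derivative is $O(|b|^2+\beps W^2)$. Since $\Gamma(\pm\infty)=e^{\pm i\alpha}$, near the $k$th excursion
\begin{equation*}
\widehat B(x)=\widehat B(0)e^{i(2k-1)\alpha}\Gamma(x-T_k)+o(1).
\end{equation*}
By \eqref{HL} the modes $n\pm1$ have constant moduli and linear phases on $[0,x_1]$, up to relative errors $O(\beps W^4)$. Use \eqref{F}, and estimate $J_{n-2}$ and $J_{n+1}$ by \eqref{J}. This gives
\begin{align*}
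y_+(x_1)-y_+(0)&=\eps\Im\Bigl(C_+\int_0^{x_1}e^{iD_+x}\widehat B^2dx\Bigr)+O(\eps),\\
y_-(x_1)-y_-(0)&=\eps\Im\Bigl(C_-\int_0^{x_1}e^{iD_-x}\widehat B\,dx\Bigr)+O(\eps),
\end{align*}
where $c\le|C_\pm|\le C$ and, with the values at $x=0$,
\begin{equation*}
D_+=12+2\nu-\frac{\varkappa_0\lambda_{n+1}N_{n+1}}\mu\ge\nu+7,\quad
D_-=\nu-\frac{12\mu_{n-1}+2\varkappa_0\lambda_{n-1}N_{n-1}}\mu\le-2.
\end{equation*}
Integrate by parts. The boundary terms are bounded, and the $k$th excursion contributes the factor $e^{iD_+T_k+4ik\alpha}$ or $e^{iD_-T_k+2ik\alpha}$ times a fixed multiple of, respectively,
\begin{align*}
\int e^{iD_+x}d\Gamma^2&=i\sin^2\alpha\,(\nu\cos\alpha-D_+)\int e^{iD_+x}\sech^2\sigma(x-x_c)dx,\\
\int e^{iD_-x}d\Gamma&=i\sigma\sin\alpha\int e^{iD_-x}\sech^2\sigma(x-x_c)dx.
\end{align*}
Both numbers are separated from zero. Therefore
\begin{equation*}
\mathbf e\cdot(y(x_1)-y(0))\ge\eps\Bigl(\sum_{k=1}^K\Phi_k(T_k)-C-o(1)\Bigr).
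\end{equation*}
Here $C$ does not depend on $K$. The coefficients of $\Phi_k$ are determined by $\mathbf e$ and the data at the base, and they range over compact sets as in Lemma \ref{lem selection}. It remains to choose the zeroes by that lemma with $A=C+2$.
\end{proof}

\section{Matching of the stages}\label{s matching}

We call a positive function \emph{almost increasing} if $N(\tau^1)\le CN(\tau^2)$ for $\tau^1\le\tau^2$, and define \emph{almost decreasing} similarly.

\begin{prop}\label{prop stages}
For $n\ge0$ there exist solutions $z^{(n)}$ on $[0,\tau_{n+1}]$ with the data \eqref{data} and with zero satellites above level $n$. For $n\ge1$ the data of $z^{(n)}$ and $z^{(n-1)}$ differ only on the band $n^*$, and off this band
\begin{equation}\label{close}
|w^{(n)}-w^{(n-1)}|\le\eps^4\text{ on }[0,\tau_n].
\end{equation}
The solution $z^{(n)}$ has the following properties.
\\
1. On stage $n$ the conditions \textup{(A)} and \textup{(B)} hold, $N_n+N_{n^*}\ge\theta\eps/2$, $N_{n-1},N_n\ge c\eps$, and $N_{n+1}$ is almost increasing.
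\\
2. On the quiet part of stage $n$,
\begin{equation*}
|N_{n-1}-\theta^2\eps|\le C_0\theta^3\eps,\qquad|N_n-\theta\eps|+|N_{n+1}-(1-\theta)\eps|\le\theta^3\eps.
\end{equation*}
3. On the quiet parts of stages $n-1$ and $n$ one has $N_{n^*}\le\eps^9$. This function is almost increasing on the first and almost decreasing on the second. Moreover, $N_{n^*}(\tau_{n+1})\le e^{-\theta S/10}$ and, for $n\ge1$,
\begin{equation}\label{seed}
|z_{n^*}|\le\exp(-\sqrt\theta S/8)\text{ on }[0,\tau_{n-1}^*].
\end{equation}
\end{prop}

The proof is by induction. All the inequalities will be obtained with room to spare. Since $\sum_{j>n}E_j^4\le\eps^3$, they pass through \eqref{close} to the later solutions.

Let us first record what they imply about a satellite $k^*$, as far as the solution has been constructed. Before $\tau_{k-1}$ and after $\tau_{k+1}^*$ Lemma \ref{lem elliptic} applies. Level $k$ is upper in $O(\ln(1/E_k))$ stages $j$, and in them $E_j\ge E_k^{10/9}$. So these two periods change $\ln N_{k^*}$ by at most $1/E_k$. The three active parts between them change it by $O(E_k^{-5/4})$, by \eqref{w}. On the quiet part of stage $k$ it changes by at most $2\theta_kS_k$, by \eqref{model}. Since the satellite makes an excursion in stage $k$, we get
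\begin{equation}\label{history}
\begin{gathered}
N_{k^*}\le e^{-2/E_k}\text{ outside }[\tau_{k-1}^*,\tau_{k+1}],\qquad\Omega_{k^*}\le e^{3\theta_kS_k},\\
N_{k^*}\ge E_ke^{-4\theta_kS_k}\text{ after }\tau_k^*.
\end{gathered}
\end{equation}

The next lemma introduces a new satellite without destroying the previous stages.

\begin{lem}\label{lem seed}
Let $n\ge1$, and let $z^{(0)},\dots,z^{(n-1)}$ be constructed. There is a family of initial values of the satellite $n^*$ for which \eqref{close}, \eqref{seed} and the claims of the third part concerning stage $n-1$ hold. At $\tau_n$ its members are outgoing, the tangent vector is in the cone, and $\xi_+$ runs over $(0,\eps^5]$.
\end{lem}

\begin{proof}
Let $\psi$ solve the linear equation with $\lambda=\lambda_{n^*}$ and with the potential $q$ of $z^{(n-1)}$. To the first order $\xi$ is an invertible real-linear function of $z_{n^*}$. Normalise $\psi$ so that it corresponds to $(\xi_+,\xi_-)=(1,0)$ at $\tau_{n-1}^*$. As above, $|\ln|\psi||\le\eps^{-4/3}$ on $[0,\tau_{n-1}^*]$. Take the initial value $\zeta\psi(0)$ with $0\le\zeta\le e^{-10\theta S}$.

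\emph{The interval $[0,\tau_{n-1}^*]$.} Here we let $w$ mean $\ln(z/\zeta)$ on the new band. We claim that, as long as $w$ stays within $\eps^4$ of its value for $\zeta=0$,
\begin{equation}\label{past}
\int_0^\tau|\partial q|+\sup_\lambda|\partial w|\le\zeta e^{8\theta S}.
\end{equation}
Integration in $\zeta$ then shows that the proviso always holds.

Give a satellite $p=k^*$ the weight $\pi_p:=N_p/E_k$ after the time $\tau_k^*$. In all other cases let $\pi_p:=1$. In stage $j<n$, with the notions of that stage, put
\begin{equation*}
\cD:=\zeta e^{\theta S}+\int_0^\tau|\partial q|+\sup_{\text{low }\lambda}|\partial w|+\sup_{\text{upper }p}\pi_p|\partial w_p|.
\end{equation*}
The first term dominates the contribution of the factor $\zeta$ to $\cU$, so $\cU\le C_0\cD$. Let us show that $\cD$ grows in stage $j$ by a factor at most $\exp(\theta_j^3S_j)$.

When a level $k$ becomes low, Lemma \ref{lem band} and \eqref{history} show that $\cD$ is multiplied by at most $Ce^{4\theta_kS_k}=e^{o(S_j)}$. On the active part \eqref{w} gives $\cD'\le C\mu_j\cD$, and so another factor $e^{o(S_j)}$.

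On the quiet part every upper satellite satisfies, for $\tau^1\le\tau^2\le\tau$,
\begin{equation*}
\frac{\pi_p(\tau)N_p(\tau^1)}{\pi_p(\tau^1)N_p(\tau^2)}\le e^{1/E_j},\qquad\frac{N_p(\tau)N_p(\tau^1)}{N_p(\tau^2)}\le E_j^7\widehat E_p.
\end{equation*}
For $j^*$ and $(j+1)^*$ this follows from their smallness and almost monotonicity. For the others it follows from Lemma \ref{lem elliptic} and \eqref{history}. Take $\mathcal S=\emptyset$ and let $\cD_0:=\cD(\tau_j^*)$. Lemma \ref{lem Wronskian} gives, for the upper satellites,
\begin{equation*}
\cG\le e^{2/E_j}\cD_0+E_j\cE,\qquad\pi_p|\partial w_p|\le e^{2/E_j}(\cD_0+\cE).
\end{equation*}
Now Lemma \ref{lem slow} with $\vartheta=0$ yields $\cE\le\exp(C_0\theta_j^4S_j+o(S_j))\cD_0$, and the same bound follows for $\cD$.

This proves the bound for stage $j$. By \eqref{sums}, $\cD\le\zeta e^{2\theta S}$ on $[0,\tau_{n-1}^*]$. Removing the weights by \eqref{history} and using Lemma \ref{lem band} we get \eqref{past}.

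\emph{The interval $[\tau_{n-1}^*,\tau_n]$.} By \eqref{past}, at its left endpoint $\xi/\zeta$ and $\partial\xi$ equal $(1,0)+o(1)$, and $\cE=o(1)$. As long as \eqref{close} holds and $|\xi|\le\eps^5$, we have $\nu\ge0.9$, $\sigma\ge\sqrt\theta/5$ and $\vartheta\le2\theta$, so Lemma \ref{lem box} applies. The solution is outgoing, and the tangent vector stays in the cone. Off the new band this gives $|\partial w|\le C\cE\le C\partial\xi_+$. Integrating in $\zeta$, we see that $w$ changes by at most $C\xi_+\le C\eps^5$, so \eqref{close} persists.

The interval has length at least $S$ in the variable $x$. Hence $\xi_+(\tau_n)\ge\zeta\exp(\sqrt\theta S/7)$, and $\xi_+(\tau_n)$ reaches $\eps^5$ at some $\zeta\le\exp(-\sqrt\theta S/7)<e^{-10\theta S}$. We restrict the family to the positive $\zeta$ up to this value. The remaining claims follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop stages}]
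For $n\ge1$ take the family of Lemma \ref{lem seed}. For $n=0$ take small positive multiples of the initial value corresponding to $(\xi_+,\xi_-)=(1,0)$; they have the same properties at $\tau_0$. By Lemma \ref{lem box} the exit time is less than $W$ for $\xi_+(\tau_n)=\eps^5$ and exceeds $W^2$ for small $\xi_+(\tau_n)$. So the family contains a fan with base $0$.

Let $\Sigma:=(N_{n-1}+N_n)(\tau_n)$ for one of its members. By the induction hypothesis or \eqref{data}, $|\Sigma-\eps-\theta^2\eps|\le C_0\theta^3\eps$. Consider the path in the $y$-plane which starts at $y(\tau_n)$ and consists of two segments. The first lowers $y_-$ to $\ln(\Sigma/\eps-1)$. The second raises $y_+$ to $\ln(1-\theta)$. The length of the path is at most $2\eps^{-1/5}$.

Mark points along the path, including its corner and its end, at distances at most $\theta^4$. Apply Lemma \ref{lem step} repeatedly, with $\mathbf e$ directed to the next marked point, until the distance to that point is at most $\theta^4$. At a base the values of $y$ agree up to $o(1)$, so each application decreases this distance by at least $\eps/2$ for all members. Thus $y$ follows the path within $3\theta^4$, and reaches its end in the time at most $C\eps^{-6/5}W^2<\frac13\eps^{-5/4}$. Finally take one more zero from Lemma \ref{lem selection}, and let $z^{(n)}$ be the member given by the first part of Lemma \ref{lem fan}.

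We check (A), (B) and (C), by continuity in time, for all the solutions that were followed. By Lemma \ref{lem actions}, $y$ changes by $o(1)$ during a bounded number of excursions and sojourns in the box, including the last long sojourn. By \eqref{total},
\begin{equation*}
N_n+N_{n^*}=\Sigma-N_{n-1}-N_{n+1}+o(\eps).
\end{equation*}
Along the first segment this gives $\nu\ge0.9$ and $\sigma\ge\sqrt\theta/5$, while $\vartheta\le2\theta$. Along the second it gives $\nu\ge0.9\,\theta$, while $\vartheta\le2\theta^2$. Hence (C) holds.

Outside the stages $k-1,k,k+1$ the function $\ln N_k$ changes in total by at most $2\sum E_j^{1/4}\le0.01$, by Lemmas \ref{lem elliptic} and \ref{lem actions}. The same holds at every point of a band after it becomes low. In stage $n$ the modes $n\pm1$ follow the path, and $N_n\ge c\eps$ because $|a|^2\ge g$ on the homoclinic loop. Together with \eqref{history}, \eqref{sums}, Lemma \ref{lem band} and the bound $\int_0^\tau|q|\le C_0\sum_{j\le n}S_j$, this gives (A) and (B) with room to spare.

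The first two parts of the proposition are now proved. After its last excursion $z^{(n)}$ is incoming, and by Lemma \ref{lem box} $\ln|\xi|^2$ decreases at the rate at least $\frac32\sigma\ge\theta/5$. This gives the rest of the third part.
\end{proof}

\section{Proof of the main result}\label{s proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{close}, \eqref{seed} and (A), the solutions $z^{(n)}$ converge in $L_2(\lambda\,d\mathfrak m)$, uniformly on compact subintervals of $[0,\tau_\infty)$, to a solution $z$ of \eqref{system}. Let $u$ be the corresponding solution \eqref{ansatz} of \eqref{K}. It is real and radial. Since $V$ is close to one, $\tau_\infty$ corresponds to a finite time $t^*$.

\emph{Decay of the data.} On the band $p$ of a level $k\ge1$, the derivatives of order $j$ of the Fourier transforms of $u_0$ and $u_1$ are bounded by $C_j|z_p(0)|\delta_p^{-j-1}$, where $C_j$ does not depend on $p$. By \eqref{widths}, \eqref{data} and \eqref{seed}, this is at most
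\begin{equation*}
C_j\exp\bigl(-\tfrac12E_k^{-\frac15}+(j+1)E_k^{-\frac1{10}}\bigr)\quad\text{or}\quad C_j\exp\bigl(-\tfrac18\sqrt{\theta_k}S_k+20(j+1)\theta_kS_k\bigr)
\end{equation*}
for a main mode or a satellite, respectively. By \eqref{theta to 0} and \eqref{sums} both expressions decay faster than every power of $\lambda_k\le2^k$. There are finitely many other bands, and they are separated from zero. Hence $u_0$ and $u_1$ are Schwartz functions. By \eqref{w} the solution belongs to all Sobolev spaces for $t<t^*$, and so it is the solution of Proposition \ref{prop local}.

\emph{Smallness of the data.} The main modes are purely imaginary at $\tau=0$, so they do not contribute to $u_0$. On the bands of the satellites $\lambda\ge1$. Therefore
\begin{equation*}
\|u_0\|_{H^{s_0}}^2+\|u_1\|_{H^{s_0-1}}^2\le C_{s_0}\Bigl(\sum_{k\le0}E_k+\sum_{k\ge1}4^{s_0k}\exp(-E_k^{-\frac15})\Bigr).
\end{equation*}
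The first sum is $O(E_0^{9/10})$. By \eqref{sums} the second also tends to zero as $E_0\to0$ with $\theta_0$ fixed.

\emph{Blow-up.} By Proposition \ref{prop stages} and Lemma \ref{lem band}, throughout stage $n$ the integral of $|z|^2$ over the bands of level $n$ is at least $\theta_nE_n/4$. Hence on this stage
\begin{equation*}
\|u\|_{H^s}^2+\|u_t\|_{H^{s-1}}^2\ge c_s\lambda_n^{2s-2}\theta_nE_n
\end{equation*}
with $c_s>0$ independent of $n$. By \eqref{theta to 0} the ratio of consecutive right-hand sides tends to $4^{s-1}$. So they tend to infinity for every $s>1$. Thus $t_\infty=t^*$, and the proof is complete.
\end{proof}

\end{document}
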